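\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{The discrepancy of planar convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bE}{{\mathbb E}\,}
\newcommand{\D}{{\rm d}}
\newcommand{\one}{{\bf 1}}
\newcommand{\sX}{{\sf X}}
\newcommand{\sT}{{\sf T}}
\newcommand{\bt}{{\bf t}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\maketitle

\begin{abstract}
Given $N$ points in the unit square, compare the number of points in a convex subset with $N$ times its area. Schmidt proved in 1975 that the largest deviation is always at least of order $N^{1/3}$. Beck showed in 1988 that the order $N^{1/3}\log^4N$ can be achieved. We prove that no positive power of the logarithm is necessary: there are sets with deviation $N^{1/3}(\log N)^{o(1)}$. They are assembled from random cut-and-project sets, whose windows are displaced in a pattern that convex curves cannot follow efficiently.
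\end{abstract}

\section{Introduction}\label{sec1}

How evenly a finite set can be distributed with respect to all convex sets is one of the classical questions of discrepancy theory; see the books \cite{BC87,Mat99}. In the plane it concerns the minimal isotropic discrepancy
$$ D(N)=\inf_P\,\sup_K\big|\#(P\cap K)-N|K|\big|.$$
Here $P$ runs through the $N$-point subsets of $[0,1]^2$, $K$ runs through the convex subsets, and $|K|$ is the area. Schmidt \cite{Sch75} proved a lower bound of order $N^{(d-1)/(d+1)}$ in every dimension $d\ge2$. For $d\ge3$, independent random points attain this order up to logarithmic factors, by a theorem of Stute \cite{Stu77}. The plane is different, since neither random points nor lattices (see \cite{PS19}) do better than $N^{1/2}$. Nevertheless, Beck \cite{Bec88} showed that Schmidt's exponent is correct, so that
\begin{equation}\label{1.1}
N^{1/3}\ll D(N)\ll N^{1/3}\log^4N.
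\end{equation}
Here and below, $f\ll g$ means $f\le Cg$, and $C$ denotes absolute constants. We know of no published improvement of either inequality. (For triangles, where the order is $N^{1/4}$, a logarithmic gap was recently closed by Smirnov \cite{Smi26}.)

The bounds (\ref{1.1}) leave open which power of the logarithm is the right one. We show that the exponent is zero.

\begin{theorem}\label{T1}
For every $\varepsilon>0$ and all sufficiently large $N$,
$$ D(N)\le N^{1/3}(\log N)^\varepsilon.$$
Thus $D(N)=N^{1/3}(\log N)^{o(1)}$.
\end{theorem}

Our proof does not give $D(N)\ll N^{1/3}$, and whether this holds remains open.

The following heuristic, which is not used in the proof, explains the difficulty. Rescale to density $n=N^{1/3}$ in a square of side $n$, and fill patches of side $\ell$ with independent random lattices. A convex set has large discrepancy when its boundary runs along many lattice rows. In each dyadic range of frequencies, the rows met by chance contribute about $n/\ell$, and the rows that the boundary can reach by turning contribute about $n\sqrt\ell$. So each of about $\log n$ ranges costs at least $n$. We take $\ell$ large and remove the second contribution, by placing the rows where convex curves can hardly turn. The possibility of doing so comes from our second result.

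Let $g$ be a convex or concave function on an interval. Its {\em trace} is the curve of all points $(x,g(x),\theta)\in\R^3$, where $\theta$ is the slope of a supporting line at $x$.

\begin{theorem}\label{T2}
For every $M\ge1$ there are smooth functions $A>0$ and $U$ on $\R^3$, with $A-1$ and $U$ compactly supported in $(0,1)^3$, such that
\begin{equation}\label{1.2}
\int_{\{U>M\}}A\,\D x\,\D y\,\D\theta\ge\frac12,
\end{equation}
while every trace $\mathcal T$ satisfies
\begin{equation}\label{1.3}
\int_{\mathcal T\cap(0,1)^3}A\,\D x\le3,\qquad \int_{\mathcal T\cap\{U>M/2\}}|\D\theta|\le\frac{16}{M}.
\end{equation}
\end{theorem}

The iteration which proves Theorem \ref{T2} is in the style of the laminate proofs of Ornstein's non-inequality \cite{Orn62,CFM05}. Cut-and-project sets go back to Meyer \cite{Mey72}, and we average over them with the formulas of Siegel \cite{Sie45} and Rogers \cite{Rog55}. Uniformity in $K$ is obtained by combining exponential estimates with nets of convex bodies of Bronshtein's type \cite{Bro76}, as was done for random polytopes by Brunel \cite{Bru17} and by Hug and Schneider \cite{HS20}.

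We write $\jb{x}=1+|x|$ and ${\rm e}(x)=e^{2\pi ix}$. We often use that a sum $Y$ of independent random variables with values in $[0,1]$ satisfies
\begin{equation}\label{1.4}
\bP(Y\ge2\,\bE Y+x)\le e^{-x}.
\end{equation}

Theorem \ref{T2} and a discrete version of it are proved in Section \ref{sec2}. The latter is iterated in Section \ref{sec3}. In Section \ref{sec4} we define the point set in a tile of polylogarithmic size. Its discrepancy is estimated in Sections \ref{sec5} and \ref{sec6}, and the tiles are put together in Section \ref{sec7}.

\section{Convex chains of line elements}\label{sec2}

\begin{proof}[Proof of Theorem \ref{T2}]
Put $\sX=\partial_x+\theta\partial_y$ and $\sT=\partial_\theta$, so that $\D f=\sX f\,\D x+\sT f\,\D\theta$ along traces. Call a pair $(\alpha,\beta)$ of smooth functions {\em admissible} if $\alpha-x$ and $\beta$ have compact support in $(0,1)^3$, if $A:=\sX\alpha>0$, and if the {\em state}
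$$ (s_1,s_2,U):=(\sT\alpha,\ \sX\beta/A,\ \sT\beta)$$
satisfies $|s_1|<2$, $|s_2|<2$ and $U>-2$.

Every admissible pair satisfies (\ref{1.3}). Indeed, we may assume that $g$ is defined on $\R$. Then, along its trace,
$$ \int(A-1)\,\D x=-\int s_1\,\D\theta\le2,\qquad \int U\,\D\theta=-\int s_2A\,\D x.$$
The first relation gives the first bound. Since $\theta$ is monotone, the second gives $\int U\,|\D\theta|\le6$, and the second bound follows from $U>-2$.

To obtain (\ref{1.2}), let
$$\Psi=-e^{-U}-3s_1^2-3s_2^2,\qquad \mathcal J=\int_{(0,1)^3}A\Psi\le0,$$
and let $O\subset(0,1)^3$ be the open set where $|s_1|<1$, $|s_2|<1$ and $-1<U<M+1$. We claim that if $\int_OA\ge1/10$, then there is an admissible pair for which $\mathcal J$ is larger by at least some $c(M)>0$. Starting from $(x,0)$, where $\mathcal J=-1$, we then reach in finitely many steps a pair with $\mathcal J\ge-1$ and $\int_OA<1/10$. Outside $O$ we have $U\ge M+1$ or $\Psi\le-e$. Since $A$ has integral one over the cube, the left side of (\ref{1.2}) is at least $1-1/10-1/e>1/2$.

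To prove the claim, take a smooth $\chi\ge0$ with support in $(-2,2)$ that equals one on $[-1,1]$, and a nonzero $f\in C_c^\infty((0,1)^2)$. For large $\lambda$ put
$$ u=\lambda^{-1}f(x,y)\chi(\theta/\lambda),\qquad v=-\lambda^{-3/2}f_y(x,y)\chi(2\theta).$$
We take $f$ so small that $|\sX u|\le1/2$ for all $\lambda\ge1$. On the support of $v$ we have $\sT\sX u=f_y/\lambda$. Therefore, with some $c>0$,
$$ \int\sX u\,\sT v=c\lambda^{-5/2},\quad \int\sX u\,\sT u=0,\quad \int\big((\sT u)^2+(\sX v)^2+(\sT v)^2\big)\ll\lambda^{-3}.$$
For a state as in the definition of $O$, Taylor's formula gives
\begin{equation}\label{2.1}
\begin{split}
\int(1+\sX u)\Big[\Psi\Big(s_1+\sT u,\ s_2+\frac{\sX v}{1+\sX u},\ U+\sT v+s_2\sT u\Big)&-\Psi(s_1,s_2,U)\Big]\\
&\ge e^{-M-1}c\lambda^{-5/2}-C\lambda^{-3},
\end{split}
\end{equation}
because all other first order terms have integral zero. We fix $\lambda$ so large that this is positive and the three increments are at most $1/2$ in modulus.

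Cover at least half of the $A$-mass of $O$ by finitely many disjoint cubes in $O$, on each of which $A$ and the state are very close to constants $A_*$ and $(s_1,s_2,U)$. In such a cube consider the maps
$$ \Theta(x,y,\theta)=\Big(\frac{A_*(x-x_0)}{\eta},\ \frac{A_*(y-y_0-\theta_0(x-x_0))}{\eta^2},\ \frac{\theta-\theta_0}{\eta}\Big).$$
They satisfy $\sX(u\circ\Theta)=A_*\eta^{-1}(\sX u)\circ\Theta$ and $\sT(u\circ\Theta)=\eta^{-1}(\sT u)\circ\Theta$. If $(x_0,y_0,\theta_0)$ runs through a suitable rectangular grid, the cells $\Theta^{-1}([0,1]^2\times[-2\lambda,2\lambda])$ tile the space. For small $\eta$, the cells contained in the cube fill most of it. In each of them we add $\eta\,u\circ\Theta$ to $\alpha$ and $\eta\,(v+s_2u)\circ\Theta$ to $\beta$. Up to arbitrarily small errors, the new value of $A$ is $A_*(1+\sX u)$ and the new state is the one in (\ref{2.1}). The new pair is admissible. Since $\int\sX u=0$, the functional $\mathcal J$ grows by a fixed fraction of $\int_OA$.
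\end{proof}

We need the following discrete form.

\begin{lemma}\label{L1}
For every integer $M\ge1$ there are arbitrarily large integers $J$, and integers $B,D_0$, with the following properties. With $w=1/(MJ)$ we have
$$ w^{-1}\le B\le w^{-2},\qquad J/(4w^2)\le D_0\le Bw^{-2}.$$
There are sets $\mathcal D_i\subset([0,B]\times[0,1])\cap w\Z^2$, $i\in\Z$, of cardinality $D_0$, on all of which the second coordinate has the same distribution. For $\lambda\ge1$ and every trace over an interval of length one, there are only $O(\lambda^{13}J)$ triples $(i,y,\theta)$ with $(y,\theta)\in\mathcal D_i$ for which the trace has a point $(x',y',\theta')$ with
$$ |x'-i/B|\le\lambda/B,\qquad |y'-y|\le\lambda w,\qquad |\theta'-\theta|\le\lambda w.$$
\end{lemma}

\begin{proof}
Take $A,U$ from Theorem \ref{T2}, an integer $A_0\ge M+\max A$, a large $J$, and $B=A_0J$. Let $\mathcal B$ consist of the triples $(jA_0+i,y,\theta)$ for which $p=(j/J,y,\theta)\in J^{-1}\Z\times w\Z^2$ satisfies $U(p)>M$, and $i$ is an integer with $0\le i<A(p)$. By (\ref{1.2}), $D_0:=|\mathcal B|$ obeys the stated bounds. Define
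$$ \mathcal D_i=\{(y+j,\theta):\ 0\le j<B,\ ((i-j)\bmod B,\,y,\theta)\in\mathcal B\}.$$
Only the last assertion needs a proof. For $\lambda\ge w^{-1/2}$ the trivial bound $O((B+\lambda)D_0)$ suffices. Otherwise, only the part of the trace with slopes in $[-1,2]$ matters, and it comes close to only $O(1)$ of the translates of $\mathcal B$ used above. So we extend this part linearly and count triples of $\mathcal B$.

Call an index active if it is the first coordinate of a counted triple. Consider the $J$ blocks of $A_0$ consecutive indices and their intervals $[j/J,(j+1)/J]$. For all but $O(\lambda w^{-1/4})$ blocks, the slope varies by at most $w^{1/4}$ on the interval enlarged by $\lambda/B$. By uniform continuity of $A$, such a block has at most $2+J\int A\,\D x$ active indices, where we integrate along the trace over its interval. The other blocks contain $O(A_0w^{-3/4})$ indices, which is less than $J$. By (\ref{1.3}), there are $O(J)$ active indices.

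An active index $i$ occurs with $O(\lambda)$ values of $y$ and with $O(\lambda+\vartheta_i/w)$ values of $\theta$, where $\vartheta_i$ is the variation of the slope within $\{U>M/2\}$ over $|x-i/B|\le\lambda/B$. By (\ref{1.3}), $\sum\vartheta_i/w\ll\lambda J$. The total is $O(\lambda^3J)$.
\end{proof}

\section{The phase field}\label{sec3}

From now on $M$ is a large integer, $J,B,D_0,w$ are fixed as in Lemma \ref{L1}, and $N$ is large in terms of $M$. Let $\ell=\lceil\log^{100}N\rceil$, let $m$ be minimal with $M^m\ge\ell^{12}$, and put
$$ k=(B/w)^m,\qquad W=(k\ell)^{100},\qquad L=kW^2,\qquad r=\frac{W^2}{\ell}=\frac{L}{k\ell},$$
$$ L_j=LB^{-j},\quad W_j=Ww^j,\quad H_j=BL_jW_j,\quad H=H_0,\quad h=H_m=\frac Hk=BW^3.$$
All these numbers are bounded by a power of $\log N$ depending on $M$. Let $n$ be the largest multiple of $L$ with $n^3\le N$. We write $\|y\|$ for the distance from $y$ to $H\Z$. The letter $\Lambda$ denotes any quantity of the form
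$$ C^m\exp\big(C\sqrt{\log L}\big)$$
with an {\em absolute} constant $C$. It may change from line to line, and it absorbs powers of $\log L$. For given $C$ and $\varepsilon$ we have $\Lambda\le(\log N)^\varepsilon$, if first $M$ and then $N$ is large. Our aim is therefore the bound $\Lambda n$.

We divide $[-5L,5L)^2$ into nested grids. The squares of side $L_j$, $0\le j\le m$, form {\em generation} $j$. The squares $\Pi$ of side $\ell$ are called {\em pieces}. Fix uniformly distributed sequences $({\bf e}_j)$ in the unit sphere of $\R^5$ and $({\bf u}_j)$ in the unit circle. A {\em node} of generation $j$ consists of a square of generation $j$ and of digits
$$(y_i,\theta_i)\in\mathcal D_{\lfloor{\bf u}_i\cdot z_{i+1}/L_{i+1}\rfloor},\qquad 0\le i<j,$$
where $z_i$ is the center of the square of generation $i$ containing the given one. The affine map of the node is
$$ \psi(z)=\sum_{i<j}W_i\big(L_iy_i+\theta_i\,{\bf u}_i\cdot(z-z_{i+1})\big)\,{\bf e}_i\in\R^5.$$

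Lines are written as $z(x)=z_0+x\bt$ with $|\bt|=1$. Let a line, a unit vector $\omega\in\R^5$ and a trace be given. A node of generation $j$ is {\em met} if the trace has a point $(x,y,\theta)$ such that $z(x)$ is within $10L_j$ of the square, and
$$ |y-\omega\cdot\psi(z(x))|\le10H_j,\qquad |\theta-\omega\cdot\partial_\bt\psi|\le10W_j.$$

\begin{lemma}\label{L2}
At most $(CJ)^m$ nodes of generation $m$ are met.
\end{lemma}

\begin{proof}
If a node is met, then so is its parent. Fix a node of generation $j$, and put $\eta=\omega\cdot{\bf e}_j$ and $\vartheta=\bt\cdot{\bf u}_j$. Trivially, only $O(BD_0)=O(w^{-6})$ of its children are met. If $\eta\vartheta\ne0$, regard
$$\frac{g(x)-\omega\cdot\psi(z(x))}{\eta L_jW_j}$$
as a function of ${\bf u}_j\cdot z(x)/L_j$. It is convex or concave. Since $H_{j+1}=wL_jW_j$, the last digit of a child that is met is counted in Lemma \ref{L1}, with $\lambda=C/|\eta\vartheta|$, over one of $O(1)$ unit intervals. Each index belongs to $O(1/|\vartheta|)$ squares near the line. Hence the number of children met is
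$$ \ll J\,\big[\min(|\eta|^{-1},w^{-1})\min(|\vartheta|^{-1},w^{-1})\big]^{14}.$$
The functions ${\bf e}\mapsto\log\min(|\omega\cdot{\bf e}|^{-1},w^{-1})$ form an equicontinuous family, and their spherical means are bounded by an absolute constant. So their sums over ${\bf e}_0,\dots,{\bf e}_{m-1}$ are at most $Cm$ for large $m$, uniformly in $\omega$. The same holds on the circle. Multiplying the bounds proves the lemma.
\end{proof}

Choose a family $\mathcal P$ of $rw^m$ matrices in $[0,1]^{5\times2}$ such that, for all unit vectors $\omega,\bt$ and all intervals $I$,
\begin{equation}\label{3.1}
\#\{{\sf P}\in\mathcal P:\omega\cdot{\sf P}\bt\in I\}\ll|\mathcal P||I|+\log W.
\end{equation}
A random family has this property, by (\ref{1.4}) and a union bound over a grid of parameters. Independently for each piece $\Pi$, with center $z_\Pi$, we now put
$$ \psi_\Pi(z)=\psi(z)+h{\sf y}+W_m{\sf P}(z-z_\Pi).$$
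Here $\psi$ belongs to a uniformly chosen node whose square is the square of generation $m$ containing $\Pi$, and ${\sf y}\in[0,1]^5$ and ${\sf P}\in\mathcal P$ are uniform and independent. The gradient $\nabla\psi_\Pi$ is $O(W)$ and takes at most $2^mr$ values ${\bf g}$. Their probabilities $p({\bf g})$ do not depend on $\Pi$.

Let a line, a vector $\omega\ne0$ and a trace be given. We say that $\Pi$ is {\em $u$-hit} if some point $(x,y,\theta)$ of the trace satisfies
$$ {\rm dist}(z(x),\Pi)\le5\ell,\qquad \|y+\omega\cdot\psi_\Pi(z(x))\|\le h,\qquad |\theta+\omega\cdot\partial_\bt\psi_\Pi|\le u.$$
We call $(5\ell,h,u)$ the tolerances, and we write
$$ s=|\omega|,\qquad \rho=\frac{W(1+s)}{\ell s^2},\qquad u_0=\min(sW_m,\,h/\ell).$$

\begin{lemma}\label{L3}
The maps $\psi_\Pi$ can be chosen so that the following holds for all lines.

{\rm(a)} Let $s\le W^{5/2}$ and $1/\ell\le u\le u_0$. If the slopes of a trace lie in an interval of length $O(\Delta)$, and $\Delta_1=\min(\Delta,sW)$, then the number of $u$-hit pieces is at most
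$$ \Lambda\Big(1+\rho u+\frac{\min(\Delta_1,\ \ell^{-12}(1+s^2)W)}{u}+\sqrt{L\Delta_1/h}\Big).$$

{\rm(b)} Let $s\ge W^{5/2}$. For each ${\bf g}$, the trace of an affine function $W$-hits only $O(rp({\bf g})+\log s)$ pieces with gradient ${\bf g}$.
\end{lemma}

\begin{proof}
(a) For an affine function on an interval, the number of hits is a sum of independent indicators. All relevant parameters can be rounded to a grid with $W^C$ points. By (\ref{1.4}), with probability at least $3/4$, every such count with tolerances $(5\ell,2h,2u)$ is at most $C\log W$ plus twice the expected count with tolerances $(6\ell,3h,3u)$.

Now take any trace. Only abscissae in an interval of length $O(L)$ and slopes $O(sW)$ matter. Hence only $O(1+s)$ multiples of $H$ can occur in a hit. For each of them, a hit with tolerances $(6\ell,4h,4u)$ implies that the node of the piece is met, for the unit vector $\omega/s$, by one of $O(1+1/s)$ functions $({\rm const}-g)/s$. By Lemma \ref{L2}, the pair consisting of the node and the multiple belongs to a deterministic set $\mathcal V$ with
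$$|\mathcal V|\le(CJ)^m(s+1/s).$$
In particular, the slopes of all hits lie in $|\mathcal V|$ intervals of length $20sW_m\ge u$. Since $Jw=1/M$, their total length is at most $C^m\ell^{-12}(1+s^2)W$.

Cut the trace at the slopes in $u\Z$, and keep the parts that meet these intervals. With $O(1+\sqrt{L\Delta_1/h})$ further cuts, at equidistant abscissae and at equidistant slopes, each part differs from an affine function by at most $h$ in value and $u$ in slope. The number of parts obeys the asserted bound. It remains to sum the expected counts for these affine functions.

Apart from $O(1)$ pieces for each part, a piece is relevant for at most one part. Fix such a piece and a pair in $\mathcal V$ whose square contains it. The piece chooses the node with probability $D_0^{-m}$. Given this, (\ref{3.1}) bounds the probability of the slope condition. Given also the slope condition, and since $\ell u\le h$, the value condition has probability $O(\min(1,1/s))$ over ${\sf y}$. A square of generation $m$ has $O(L_m/\ell)$ pieces near the line, and $(J/D_0)^mL_m/\ell\le4^m|\mathcal P|$. So the sum in question is at most
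$$ C^m|\mathcal P|\Big(1+\frac1s\Big)\Big(\frac{u}{sW_m}+\frac{\log W}{|\mathcal P|}\Big)\le\Lambda(1+\rho u).$$

(b) Since $\ell W\le h$ and $s\ge k$, a piece has gradient ${\bf g}$ and is hit with probability $O(p({\bf g})/k)$, also if the tolerances are doubled. There are $O(L/\ell)$ pieces near the line. In each dyadic range of $s$ we apply (\ref{1.4}) on a grid of $s^C$ parameters. The total probability of failure can be made less than $1/4$.
\end{proof}

We fix such maps $\psi_\Pi$.

\section{The point set in a tile}\label{sec4}

Put $\lambda_c=1+c/H$ for $c=0,\dots,k-1$. Let $\Gamma\subset\R^2\times\R^5$ be a Haar random lattice of covolume $c_\Gamma=n^{-1}\sum_c\lambda_c^2\asymp k/n$. Let $\Gamma'$ be its dual lattice without the origin. For $f\ge0$ we have
\begin{equation}\label{4.1}
\bE\sum_{\Gamma'}f=c_\Gamma\int f,\qquad {\rm Var}\sum_{\Gamma'}f\ll c_\Gamma\int f^2.
\end{equation}
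The first relation is Siegel's theorem \cite{Sie45}. By Rogers' formula \cite{Rog55}, the variance equals $c_\Gamma\sum\int f(ix)f(jx)\,\D x$, summed over coprime integers $i\ge1$, $j\ne0$. Each integral is at most $|ij|^{-7/2}\int f^2$.

For each unit square $q$ of the grid, with center $z_q$, we take a {\em perturbation}
$$ \epsilon_q(z)=\frac{L^2}{n}{\sf y}_q+\frac Ln{\sf P}_q(z-z_q),$$
with independent uniform ${\sf y}_q\in[0,1]^2$ and ${\sf P}_q\in[0,1]^{2\times2}$. Our basic point set has the counting measure
\begin{equation}\label{4.2}
\mu=\sum_c\sum_\Pi\sum_{q\subset\Pi}\sum_{(p,p')\in\Gamma}\one_q(\lambda_cz)\,\one_{[0,1)^5}\big(p'-\lambda_c\psi_\Pi(z)\big)\,\delta_z,
\end{equation}
where $z$ is the solution of $\lambda_c(z+\epsilon_q(z))=p$.

Let $\Omega_0=n^{0.96}$ and $\Omega_1=L^6$. For $\Omega=\Omega_i$ we define measures $0\le\mu_i^-\le\mu\le\mu_i^+$ by smoothing the two indicator functions in (\ref{4.2}): each interval factor is shortened, or lengthened, by $1/\Omega$ at both ends and then mollified at scale $1/\Omega$.

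We apply Poisson's summation formula to $\Gamma$. For each of these measures, a bar denotes the term belonging to the origin of the dual lattice, and a tilde denotes the rest. For $\mu$ itself we use the same explicit expression for $\overline\mu$, and put $\wt\mu=\mu-\overline\mu$. The barred measures have densities $O(n)$. Moreover, $\overline\mu_i^-\le\overline\mu\le\overline\mu_i^+$, and $\overline\mu=n+O(L)$ on $[-L,L]^2$.

Let $\mu_*$ be one of the four smoothed measures. Expand the smoothed indicator of $q$ in a Fourier series of period $10\ell$, with coefficients $b_q(\zeta)$. Then
\begin{equation}\label{4.3}
\wt\mu_*(z)=\sum_\Pi\sum_{q\subset\Pi}\sum_\zeta\sum_{(\xi,\omega)\in\Gamma'}j_q\,b_q(\zeta)\,\widehat a(\omega)\,\chi(z)\,F\big(\varphi_\Pi(z)+\xi\cdot\epsilon_q(z)\big)
\end{equation}
in the sense of distributions, where
$$ F(y)=c_\Gamma^{-1}\sum_c\lambda_c^2\,{\rm e}(\lambda_cy),\qquad \varphi_\Pi(z)=\nu\cdot z+\omega\cdot\psi_\Pi(z),\qquad \nu=\xi+\zeta.$$
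Here $j_q=1+O(L/n)$ is a Jacobian, and $\widehat a$ is the inverse Fourier transform of the smoothed window. For $\chi$ we may take either a smooth cutoff at scale $1$, supported within distance $1$ of $q$, or one at scale $\ell$, supported within distance $\ell$ of $\Pi$. This is possible because $|\lambda_cz-z|\ll L/h$ is small.

By partial summation, $F$, its derivative, and its first two termwise primitives are $O(nE)$, where
$$E(y)=\jb{\|y\|/h}^{-1}.$$
Put $a=|\widehat a|$ and $b=|b_q|+|\sum_{q\subset\Pi}b_q|$; the latter depends neither on $q$ nor on $\Pi$. Both decay faster than any power beyond the scale $\Omega$, and $a\ll\prod_i\jb{\omega_i}^{-1}$. The usual estimate for the Dirichlet kernel bounds $b$. Thus
\begin{equation}\label{4.4}
\int a\log(2+s)\,\D\omega\ll\log^6\Omega,\qquad \int_{s\ge s_0}a^2\,\D\omega\ll\frac1{s_0},\qquad \sum_\zeta b\ll\log^4\Omega.
\end{equation}

An {\em arc} is a convex arc of length at most $3L$ and total turning at most $n^{-1/4}$. We denote arc length by $\sigma$, the unit tangent by $\tau$, and its angle, the {\em direction}, by $\theta$. At interior corners all intermediate directions are included. We put $\D z=\tau\,\D\sigma$.

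Let $R_*\asymp n^{1/100}$ be a power of two. Sums over $R$ extend over powers of two in $(R_*,2n]$, and we always write
$$t=n/R.$$
An {\em $R$-kernel} is a function $\kappa$ with $|\kappa(z)|\le R^2\jb{Rz}^{-10}$ and spectrum in $R/2\le|\xi|\le2R$. Let $(\eta_q)$ be a smooth partition of unity by translates of one function, with $\eta_q\ge0$ supported within distance $1$ of $q$. We write $q'\sim q$ if these squares have distance at most $5$. With suprema over all $R$-kernels, define
$$ X_R(\gamma)=\frac1R\sup_\kappa\Big|\int_\gamma\wt\mu_**\kappa\,\D z\Big|,\qquad Z_{R,q}(\gamma)=\frac1R\sup_\kappa\Big|\int_\gamma\eta_q\,(\wt\mu_**\kappa)\,\D z\Big|,$$
and $Z_R=\sum_qZ_{R,q}\ge X_R$.

These quantities will be bounded by sums of positive terms. For $l\in\{1,\ell\}$ and $v_\Pi=\nabla\varphi_\Pi\cdot\tau$, put
$$ G_l(\nu,\omega;\gamma)=\sup_{y_0\in\R}\sum_\Pi\int_{\gamma\cap\Pi^+}\frac{E(y_0+\varphi_\Pi)}{\jb{lv_\Pi}^2}\,\big(\D\sigma+l^2R\,|\D\theta|\big)+\max_{\Pi,\tau}\frac{l}{\jb{lv_\Pi}}.$$
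Here $\Pi^+$ is the $4\ell$-neighborhood of $\Pi$, and only pieces with $R/9\le|\nabla\varphi_\Pi|\le9R$ are admitted. For a function $G(\nu,\omega)$ we abbreviate
$$ [G]=t\sum_{|\zeta|\le n^{0.97}}b(\zeta)\sum_{(\xi,\omega)\in\Gamma',\ s\le n^{0.97}}a(\omega)\,G(\xi+\zeta,\omega),$$
and we put $S_{l,R}(\gamma)=[G_l(\cdot\,;\gamma)]$. This does not depend on the perturbations. For a line $\fl$ and $q\subset\Pi$, we put in the same notation
$$ f_q(\fl)=\Big[\one\{R/8\le|\nabla\varphi_\Pi|\le8R\}\int\frac{E(\varphi_\Pi+\xi\cdot\epsilon_q)}{\jb{\partial_\tau(\varphi_\Pi+\xi\cdot\epsilon_q)}^2}\,\D\sigma\Big],$$
where we integrate over the part of $\fl$ within distance $3$ of $q$. Of the perturbations, this involves only $\epsilon_q$.

\begin{lemma}\label{L4}
With probability at least $9/10$, the lattice $\Gamma$ is such that the following holds for all perturbations and all arcs.

{\rm(a)} If $t\ge L^3/2$, then $X_R\ll S_{\ell,R}+R^{-1}$.

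{\rm(b)} If $t\ge L$, then $Z_R\ll S_{1,R}+R^{-1}$.

{\rm(c)} Let $t\le L$. Suppose that, within distance $10$ of $q$, the arc has no endpoint and deviates from a line $\fl$ by $O(L/R)$ in position and $O(1/R)$ in direction. Then $Z_{R,q}\ll R^{-1}+\sum_{q'\sim q}f_{q'}(\fl)$.

{\rm(d)} If $R_*\le R\le n$, and $\kappa$ has spectrum in $|\xi|\le2R$, then $\|\wt\mu_**\kappa\|_\infty\ll R^2n^{0.001}\|\kappa\|_1$.
\end{lemma}

\begin{proof}
We first discard the terms of (\ref{4.3}) with $\max(s,|\zeta|)>n^{0.97}$ or $|\nabla\varphi_\Pi|\notin[R/8,8R]$. A perturbation changes the gradient of a phase by $O(L|\xi|/n)$. The convolution of $\chi F(\cdots)$ with an $R$-kernel is always $O(n)$. It is $O_j(n(R+|\nabla\varphi_\Pi|)^{-j})$ for every $j$, if $|\nabla\varphi_\Pi|\notin[R/8,8R]$ and $|\xi|\le n+2|\nabla\varphi_\Pi|$. By the decay of $a,b$ and by (\ref{4.1}), the discarded terms have a majorant with expectation $O(n^{-20})$, which depends neither on $\kappa$ nor on the perturbations.

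Similarly, $n$ times the sum of $ab$ over all terms with $|\nabla\varphi_\Pi|\le8R$ has expectation $O(R^2L^4)$. By Markov's inequality we may assume that it is at most $R^2n^{0.001}$, and that the majorants are at most $n^{-10}$, for all dyadic $R$. This gives (d). It also shows that the part $|z|>1$ of an $R$-kernel contributes $O(R^{-1})$ in (a), (b) and (c).

Let $\varphi$ be affine with $|\nabla\varphi|\ll R$, let $v=\nabla\varphi\cdot\tau$, and let $|\nabla^j\chi|\ll l^{-j}$ for $j\le2$. Then
\begin{equation}\label{4.5}
\frac1n\Big|\int_\gamma\chi F(\varphi)\,\D z\Big|\ll\int_{\gamma\cap{\rm supp}\chi}\frac{E(\varphi)}{\jb{lv}^2}\,\big(\D\sigma+l^2R\,|\D\theta|\big)+\sum\frac{l}{\jb{lv}},
\end{equation}
where the sum is over the endpoints in ${\rm supp}\,\chi$. To see this, take a bump function $\beta$ equal to one near zero. The part of the integral with the factor $\beta(lv)$ is bounded directly. In the other part write
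$$(1-\beta(lv))F(\varphi)\,\D\sigma=\beta_1(v)\,\D F_1(\varphi),\qquad \beta_1(v)=\frac{1-\beta(lv)}{v},\quad F_1'=F,$$
and integrate by parts. We have $|\beta_1|\ll l\jb{lv}^{-1}\ll l^2R\jb{lv}^{-2}$, $|\beta_1'|\ll l^2\jb{lv}^{-2}$ and $|\D v|\ll R|\D\theta|$. So all resulting terms are as claimed, except the one in which $\chi$ is differentiated. That term has gained a factor $\jb{lv}^{-1}$, and we repeat the procedure once for it.

We apply (\ref{4.5}) to the translates of each remaining term by $|z|\le1$, and integrate against $|\kappa(z)|$. The translation changes $E$ by a factor $O(\jb{Rz})$, which is harmless. For the remaining terms, $|\xi|\le8R+n^{0.98}$.

In (b) and (c) we use cutoffs at scale $1$. The perturbation in (b), and the passage from $\gamma$ to $\fl$ in (c), change a phase by $O(L)$ and its derivative by $O(1)$. Since $L\le h$, this changes the right side of (\ref{4.5}) by a bounded factor.

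In (a) we use cutoffs at scale $\ell$. If we replace $\epsilon_q$ by $0$ and $j_q$ by $1$, we can sum over $q\subset\Pi$ before applying (\ref{4.5}), and we obtain $O(S_{\ell,R})$. The error for a single $q$ is treated by means of
$$ F(\varphi_\Pi+\xi\cdot\epsilon_q)-F(\varphi_\Pi)=\xi\cdot\epsilon_q\int_0^1F'(\varphi_\Pi+x\,\xi\cdot\epsilon_q)\,\D x.$$
On $\Pi^+$ we have $\xi\cdot\epsilon_q=O(1/L)$, with gradient $O(L^{-2})$. So the $\ell^2$ errors of a piece, including those from the $j_q$, contribute in total $O(\ell^2L^{-1}S_{\ell,R})$.
\end{proof}

Lattices with these properties will be called {\em regular}.

To bound the mean of $f_q$ over $\epsilon_q$, let $t\le L$ and $u_1=L/t$. Let $\overline E(y,v)$ be the average of $E(y+y')\jb{v+v'}^{-2}$ over the box $|y'|\le C_1Lu_1$, $|v'|\le C_1u_1$, where $C_1$ is a large absolute constant. Put $\overline S_R(\gamma)=[\overline G]$, with
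$$ \overline G(\nu,\omega;\gamma)=\sum_\Pi\one\{R/8\le|\nabla\varphi_\Pi|\le8R\}\int\overline E(\varphi_\Pi,v_\Pi)\,\D\sigma.$$
Here we integrate over the part of $\gamma$ within distance $3\ell$ of $\Pi$. In the terms of $f_q$ we have $|\xi|\asymp R$. Hence $(\xi\cdot\epsilon_q,\xi\cdot\partial_\tau\epsilon_q)$ has density $O(1/(Lu_1^2))$ on a box of size $O(Lu_1)\times O(u_1)$. Consequently, if $\gamma$ follows a line $\fl_q$ near $q$ in the sense of Lemma \ref{L4}(c), for each $q$ of some family, then
\begin{equation}\label{4.6}
\sum_q\bE[f_q(\fl_q)\mid\Gamma]\ll\overline S_R(\gamma).
\end{equation}

\section{Averages over the lattice}\label{sec5}

For a function $X$ of arcs and an interval $I$ of directions, let $X(I)$ be the supremum of $X$ over the arcs with all directions in $I$. The next lemma is where the choice of the phase field is used.

\begin{lemma}\label{L5}
Let $|I|\le n^{-1/5}$ and $\Delta=R|I|$. Then $G_l(\nu,\omega;I)\le G'+G''$ with nonnegative functions satisfying
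$$ \frac kR\int aG'\,\D\nu\,\D\omega\le\Lambda\,\frac Ll\log^6\Omega,\qquad \frac kR\int(aG'')^2\,\D\nu\,\D\omega\le\Lambda\,\frac{L\Delta}{l^2}.$$
If $\Delta\le1/l$, one can take $G''=0$.
\end{lemma}

\begin{proof}
Let $\bt$ be a unit vector with direction in $I$, and put $\nu_1=\nu\cdot\bt$.

{\em Step 1: reduction to counting, for $s\le W^{5/2}$.} In this range $G_l=0$ unless $|\nu|\asymp R$. So it suffices to bound $G_l$ by $\Lambda(\ell/l)(N'+N'')$, with functions $N',N''$ of $\omega$ and $\nu_1=O(n)$ whose norms in $\nu_1$ satisfy
\begin{equation}\label{5.1}
\int a\|N'\|_1\,\D\omega\le\Lambda r\log^6\Omega,\qquad \int a^2\|N''\|_2^2\,\D\omega\le\Lambda r\Delta/\ell.
\end{equation}
The arc is a graph over a line of direction $\bt$ through one of its points. Along the arc, $y_0+\nu\cdot z$ is a convex or concave function with slopes $\nu_1+O(\Delta)$. Replacing $\omega\cdot\psi_\Pi$ by its restriction to the line causes errors $o(1/\ell)$ in values and slopes.

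Suppose that $u_0\ge4/l$, and consider the part of $G_l$ where $|v_\Pi|\le u_0/4$. There $|\D v_\Pi|\asymp R|\D\theta|$. Decompose it dyadically according to $u\asymp\max(|v_\Pi|,1/l)$. For a given $u$, the integral of $\jb{lv_\Pi}^{-2}$ over one piece is $O((\ell+l^2u)/(lu)^2)=O(\ell/(lu))$, and the last term of $G_l$ obeys the same bound. Moreover,
\begin{equation}\label{5.2}
E(y)\ll\sum_{|i|\le k}\jb i^{-1}\one\{\|y-ih\|\le h/2\}.
\end{equation}
Hence this part is at most $\Lambda(\ell/l)\sum_uN_u/u$. The sum has $O(\log W)$ terms, with $u\in[1/l,u_0]$, and $N_u$ is one plus the maximal number of $u$-hits. The term for $u$ is present only if $\nu_1$ is within $O(u+\Delta)$ of one of the at most $2^mr$ numbers $-\omega\cdot\partial_\bt\psi_\Pi$. In particular, $|\nu_1|\ll sW+\Delta$ then.

In the rest of $G_l$, which is all of it if $u_0<4/l$, we have $\jb{lv_\Pi}\gg lu_0\jb{\nu\cdot\tau/(sW)}$. With $x=\nu_1/(sW+\Delta)$, the rest is therefore
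$$ \ll\frac{L+sW}{u_0^2}\jb x^{-2}+\frac1{u_0}\jb x^{-1}\ll\rho P,\qquad P:=\jb x^{-2}+W^{-1}\jb x^{-1}.$$
The last estimate follows by inserting the two possible values of $u_0$. Both $\|P\|_1$ and $\|P\|_2^2$ are $O(1+sW+\Delta)$. If $\Delta\le1+sW$, we assign $\rho P$ to $N'$; its norm is $O(r(1+s^{-2}))$. Otherwise we assign it to $N''$; its squared norm is $O(r\Delta\ell^{-1}(1+s^{-4}))$. Since $s^{-4}$ is locally integrable in $\R^5$, this agrees with (\ref{5.1}).

{\em Step 2: $s\le\ell^3$.} Now $\rho\ge W\ell^{-4}$, $1/u\le\ell$ and $L\Delta_1/h\le ks$. Lemma \ref{L3}(a) gives
$$ N_u/u\le\Lambda\big(\ell+\rho+\ell^{-10}(1+s^2)W+\ell\sqrt{ks}\big)\le\Lambda\rho.$$
So these terms are bounded by $\Lambda\rho P$, which has been dealt with.

{\em Step 3: $\ell^3\le s\le W^{5/2}$.} The number of hits increases with $u$, and $\sqrt{\Delta_1/\rho}\le s\sqrt\ell\le u_0$. Applying Lemma \ref{L3}(a) with $\max(u,\sqrt{\Delta_1/\rho})$ in place of $u$, we get
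$$ N_u\le\Lambda\Big(1+\rho u+\sqrt{(\rho+L/h)\Delta_1}\Big).$$
The second term is again covered by $\rho P$. The first contributes $1/u$ on a set of measure at most $\Lambda r(u+\Delta)$. If $\Delta\le u$, it goes to $N'$. Otherwise it goes to $N''$, with squared norm at most $\Lambda\ell^2r\Delta$. The third term is dominated by the other two if $\Delta\le1/l$. Otherwise it goes to $N''$, with squared norm
$$ \ll\ell^2(\rho+L/h)\Delta_1(sW+\Delta)\ll\ell^2(r+ks)\Delta.$$
By (\ref{4.4}), the integral of $a^2(r+ks)$ over the present range is $O(r\ell^{-3}+k\log W)=O(r\ell^{-3})$. Thus (\ref{5.1}) holds.

{\em Step 4: $s\ge W^{5/2}$.} If $\Delta>1/l$, each admitted piece contributes $O(\ell\jb{\partial_\bt\varphi_\Pi/\Delta}^{-1})$. For a given arc only $O(L/\ell)$ pieces contribute, and at most $2^mr$ gradients occur. To take the supremum over all arcs, we need to bound the number of pieces of each gradient. By Lemma \ref{L3}(b), applied to $k$ affine functions of the matching slope, any line has only
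\begin{equation}\label{5.3}
O\big(k(rp({\bf g})+\log s)\big)
\end{equation}
pieces of gradient ${\bf g}$ within distance $5\ell$. The sum of these bounds over ${\bf g}$ is at most $\Lambda(L/\ell)\log s$. Minkowski's inequality now gives $\int G_l^2\,\D\nu\le\Lambda L^2R\Delta\log^2s$. By (\ref{4.4}), the integral of $a^2\log^2s$ over the present range is at most $\Lambda W^{-5/2}$. Since $kL\ell^2\le W^{5/2}$, we may assign everything to $G''$.

Finally, let $\Delta\le1/l$. Replacing the arc by its projection to the line changes $\varphi_\Pi$ by $O(L)$ and $lv_\Pi$ by $O(1)$. The pieces of gradient ${\bf g}$ have a common value $v=\partial_\bt\varphi_\Pi$. If $|v|\le W$, then by (\ref{5.2}) and Lemma \ref{L3}(b) their integrals sum to
$$ \ll\ell\jb{lv}^{-2}(rp({\bf g})+\log s)\log k.$$
If $|v|>W$, the same holds with $k$ in place of $\log k$, by (\ref{5.3}). Integration over $\nu$ and summation over ${\bf g}$ give at most $\Lambda R(\ell/l)r\log s$. The last term of $G_l$ has integral $O(R2^mr\log s)$ over $|\nu_1|\le CsW$. Elsewhere it is $O(1/|\nu_1|)$ and vanishes unless $|\nu|\ll R$, which adds $O(R\log n)$. By (\ref{4.4}), we may assign everything to $G'$.
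\end{proof}

Let $X\ge0$ be a function of arcs, depending on $\Gamma$. We say that it has {\em type} $\alpha$ if
$$ \bE\big(X(I)-\alpha n\delta\big)_+\le\alpha L\qquad\mbox{for all }\delta\le n^{-1/5},$$
where $I$ is a uniformly placed interval of directions of length $\delta$, independent of $\Gamma$. Types add when functions are added.

\begin{lemma}\label{L6}
If $t\ge Ll$, then $S_{l,R}$ has type $\Lambda l^{-1}\log^{10}\Omega$. If $t\le L$, then $\overline S_R$ has type $\Lambda\log^{10}\Omega$.
\end{lemma}

\begin{proof}
By (\ref{4.4}) it suffices to treat the sum $S=t\sum_{\Gamma'}aG_l(\xi+\zeta,\omega;I)$ for a single $\zeta$. Put $\alpha=\Lambda l^{-1}\log^6\Omega$, and note that $tc_\Gamma\asymp k/R$ and $t\Delta=n\delta$. Cutting $I$ into at most $1+l\Delta$ intervals for which $G''=0$, we obtain from (\ref{4.1}) that
\begin{equation}\label{5.4}
\bE S\le\alpha L(1+l\Delta)\le\alpha(L+n\delta).
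\end{equation}
Now $S\le S'+S''$, where $S'$ is formed with $G'$ and $S''$ with $\min(G_l,G'')$. By Lemma \ref{L5} and (\ref{4.1}), $\bE S'\le\alpha L$ and ${\rm Var}\,S''\le\Lambda Ln\delta/l^2$. Therefore
$$ \bE\big(S''-\bE S''-n\delta/l\big)_+\le\frac{l\,{\rm Var}\,S''}{n\delta}\le\frac{\Lambda L}{l}.$$
Together with $\bE S''\le\bE S$ and (\ref{5.4}), this proves the first assertion.

For the second, add to the phase an affine function of the abscissa, with uniform slope $|\beta|\le Cu_1$ and with uniform value of modulus at most $CLu_1$ at a point of the arc. For suitable constants, its value and slope at each point of the arc have density $\gg1/(Lu_1^2)$ on the box defining $\overline E$. Hence
$$ \overline G(\nu,\omega;I)\ll\frac1{u_1}\int_{|\beta|\le Cu_1}G_1(\nu+\beta\bt,\omega;I)\,\D\beta.$$
So $\overline G$ inherits the decomposition of Lemma \ref{L5}. If $\Delta\le u_1$, we may first replace the arc by a segment, since this only enlarges $C_1$. Then the same inequality holds with $I$ on the right replaced by a single direction. Cutting $I$ into at most $1+\Delta/u_1$ such intervals, we bound the mean by $\alpha L(1+\Delta/u_1)=\alpha(L+n\delta)$. This replaces (\ref{5.4}), and we conclude as before.
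\end{proof}

\section{The reduction to arcs}\label{sec6}

Put $R_0=n^{1/20}$, $R_1=n/L^3$ and $\Xi=\exp\sqrt{\log L}$. Let $\phi$ be an even Schwartz function with $\widehat\phi=1$ on $|\xi|\le1/2$, and let $\Phi\asymp\jb z^{-10}$. We choose both with spectrum in the unit disc, and write $\phi_R=R^2\phi(R\,\cdot)$ and $\Phi_R=R^2\Phi(R\,\cdot)$. For an arc $\gamma$ of length at most $2L$, let $\gamma^*$ be its prolongation by unit tangent segments at both ends.

Let $\vartheta(\gamma)$ be the least angle between a tangent of $\gamma$ and a coordinate axis. Define
\begin{align*}
X_{\rm low}&=\min(1/\vartheta,\,n^{1/20})+\sum_{\mu_*}\sum_{R\le2R_1}S_{\ell,R},\\
X_{\rm high}&=\sum_{t>L}\min(1,L^3/t)\,S_{1,R}+\sum_{t\le L}\overline S_R,\\
V&=X_{\rm low}+\min(L^4,X_{\rm high}),\\
T_R(\gamma)&=\sum_q\min\big(\Xi t,\ Z_{R,q}(\gamma)+Z_{R,q}(\gamma^*)\big).
\end{align*}
In the first line we sum over the four smoothed measures, while $X_{\rm high}$ and $T_R$ refer to $\mu_1^+$. By Lemma \ref{L6},
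\begin{equation}\label{6.1}
X_{\rm low}\mbox{ has type }(\log n)^{-50},\qquad X_{\rm high}\mbox{ has type }\Lambda.
\end{equation}
For the first summand of $X_{\rm low}$, note that its mean is $O(\log n)$ if $\delta\le n^{-1/2}$, and that it is less than $n^{0.6}\delta$ otherwise.

\begin{lemma}\label{L7}
Let $\Gamma$ be regular. Then $\|\wt\mu*\phi_{R_0}\|_\infty\ll n^{0.101}$. If the boundary of a convex set $K\subset[-L,L]^2$ is cut into arcs $\gamma$ of length at most $2L$, then
$$ \big|(\wt\mu-\wt\mu*\phi_{R_0})(K)\big|\le\Lambda\sum_\gamma\Big(L+V(\gamma^*)+\sum_{t\le L}T_R(\gamma)\Big).$$
\end{lemma}

\begin{proof}
We have $|\wt\mu-\wt\mu_i^+|\le\pi_i:=(\mu_i^+-\mu_i^-)+(\overline\mu_i^+-\overline\mu_i^-)$. The density of $\overline\mu_i^+-\overline\mu_i^-$ is $O(n/\Omega_i)$, plus $O(n)$ times an average of indicator functions of grids of $O(L)$ axis-parallel strips of width $O(1/\Omega_i)$. For $i=0$, its convolution with $\Phi_{R_0}$ is $O(nR_0/\Omega_0)=O(n^{0.09})$. Together with Lemma \ref{L4}(d), this gives the first assertion.

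For a positive measure $\pi$ put
$$ \mathcal M_R(\pi,\gamma)=\frac1R\int_{\gamma^*}\pi*\Phi_R\,\D\sigma\ll\frac1R\Big|\int_{\gamma^*}\pi*\Phi_R\,\D z\Big|.$$
Since $|\one_K-\one_K*\phi_{R'}|\ll\jb{R\,{\rm dist}(\cdot,\partial K)}^{-10}$ for $R'\ge R$, we have
\begin{equation}\label{6.2}
\int|\one_K-\one_K*\phi_{R'}|\,\D\pi\ll\sum_\gamma\mathcal M_R(\pi,\gamma).
\end{equation}
A Littlewood--Paley decomposition writes $\Phi_R$ as a sum of bounded multiples of $R'$-kernels, $R'\le2R$, and of one kernel with spectrum in $|\xi|\le2R_*$. For $R\ge R_0$, the contribution of the latter is negligible by Lemma \ref{L4}(d). An arc has length $O(L/(\Omega_i\vartheta))$ inside one of the grids of strips. Hence Lemma \ref{L4}(a) gives
\begin{equation}\label{6.3}
\mathcal M_{R_i}(\pi_i,\gamma)\ll1+X_{\rm low}(\gamma^*),\qquad \mathcal M_{R_1}(\mu_1^++\overline\mu_1^+,\gamma)\ll L^4+X_{\rm low}(\gamma^*).
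\end{equation}

Now split
$$ \one_K-\one_K*\phi_{R_0}=\one_K*(\phi_{R_1}-\phi_{R_0})+\one_K*(\phi_n-\phi_{R_1})+(\one_K-\one_K*\phi_n).$$
By (\ref{6.2}) and (\ref{6.3}), we may integrate the first summand against $\wt\mu_0^+$, and the others against $\wt\mu_1^+$, instead of $\wt\mu$. Each Littlewood--Paley component of the two differences of kernels is $R^{-1}$ times the divergence of a field whose coordinates are bounded multiples of $R$-kernels. By the divergence theorem, it contributes $O(\sum_\gamma X_R(\gamma))$. By (\ref{6.2}), the third summand contributes $O(\sum_\gamma(L+\sum_RX_R(\gamma^*)))$. The terms with $R\le2R_1$ are covered by $X_{\rm low}$. It remains to bound $X_R(\gamma)+X_R(\gamma^*)$ for $\mu_1^+$ and the $O(\log L)$ values $R>2R_1$.

Here we use the positivity of $\mu_1^+$. If $\kappa$ is an $R$-kernel and $1\le R'\le R$, then for every point $p$,
\begin{equation}\label{6.4}
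\frac1R\int_{\gamma^*}\eta_q\,|\kappa(z-p)|\,\D\sigma\ll\sum_{q'\sim q}\frac1{R'}\int_{\gamma^*}\eta_{q'}\,\Phi_{R'}(z-p)\,\D\sigma.
\end{equation}
This is seen by comparing both sides on subarcs of length about $1/R'$. We integrate (\ref{6.4}) against $\mu_1^++\overline\mu_1^+\ge|\wt\mu_1^+|$. The choice $R'=R_1$ and (\ref{6.3}) yield
\begin{equation}\label{6.5}
X_R(\gamma)+X_R(\gamma^*)\ll L^4+X_{\rm low}(\gamma^*).
\end{equation}
For $t\le L$, the choice $R'=R/\Xi$ yields
$$ Z_{R,q}(\gamma)+Z_{R,q}(\gamma^*)\ll\Xi t+\sum_{q'\sim q}\ \sum_{R''\le2R/\Xi}\frac{\Xi R''}{R}\,Z_{R'',q'}(\gamma^*),$$
and hence
$$ Z_R(\gamma)+Z_R(\gamma^*)\ll T_R(\gamma)+\sum_{R''\le2R/\Xi}\frac{\Xi R''}{R}\,Z_{R''}(\gamma^*).$$
The coefficients on the right have a bounded sum. We substitute this inequality into itself until only terms $Z_{R''}$ with $t''=n/R''>L$ are left. This takes $O(\sqrt{\log L})$ steps, so it costs a factor $\Lambda$. In the last step, such a term receives a coefficient at most $\min(2,\Xi L/t'')$. With Lemma \ref{L4}(b), which also covers the range $L<t<L^3$ directly, we get
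$$ X_R(\gamma)+X_R(\gamma^*)\le\Lambda\Big(1+X_{\rm high}(\gamma^*)+\sum_{n/R'\le L}T_{R'}(\gamma)\Big).$$
The smaller of this bound and (\ref{6.5}) gives the assertion.
\end{proof}

\section{The union of the tiles}\label{sec7}

We divide $[0,n)^2$ into {\em tiles} $Q$ of side $L$. For each tile we take a copy of $\mu$, with a common lattice $\Gamma$ but with its own perturbations. We restrict it to the square $\varrho_Q[-L/2,L/2)^2$, where $\varrho_Q$ is a rotation, and we add or delete points until exactly $nL^2$ remain. Then we identify this square with $Q$ and apply a uniform random shift modulo $L$. Thus $Q$ consists of four {\em rectangles}, each of which is mapped into the domain of its copy of $\mu$ by a rigid motion with rotation part $\varrho_Q$. Functions of arcs are evaluated after this motion. The result is a multiset of $n^3$ points.

We need a version of Bronshtein's nets that also records directions.

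\begin{lemma}\label{L8}
Let $1/(2n)\le\delta\le2n^{-1/4}$. The convex bodies in $[0,n]^2$ fall into at most $\exp(C\delta^{-1}\log(4n\delta))$ classes with the following property. Each class has $O(1/\delta)$ lines $\fl_i$, and the boundary of each member is divided into consecutive parts of length at most $n\delta$. The $i$-th part lies within $O(n\delta^2)$ of $\fl_i$ and has directions within $\delta$ of that of $\fl_i$. The class determines its endpoints up to $O(1+n\delta^2)$.
\end{lemma}

\begin{proof}
Cut where the arc length passes a multiple of $n\delta$ and where the direction passes a multiple of $\delta$. Parts may degenerate to points. For each part, record its direction, rounded down to $\delta\Z$. Record also the tangential and normal coordinates of its initial point in the corresponding frame, rounded to $\Z$ and to $n\delta^2\Z$, respectively. There are $n^C$ possibilities for the first record, and $O(1+n\delta)$ for each record given the preceding one.
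\end{proof}

Call a family of arcs in $\partial K$ {\em proper} if it has bounded overlap and each arc is assigned to a tile within distance $L$ of it, in such a way that, apart from $O(n^{1/4})$ arcs, each tile receives $O(1)$ arcs.

\begin{lemma}\label{L9}
There are a regular lattice $\Gamma$ and rotations $\varrho_Q$ with the following properties. For every convex body $K\subset[0,n]^2$ and every proper family,
$$\sum_\gamma V(I_\gamma)\le\Lambda n,$$
where $I_\gamma$ is the interval of directions of $\gamma$, rotated by the rotation of its tile. Moreover, $V\le\Lambda L$ on all arcs that are segments parallel to a side of a rotated square.
\end{lemma}

\begin{proof}
Let $X$ be either of the two summands of $V$, and let $\alpha$ be its type from (\ref{6.1}). Consider the numbers $\delta_j=2^jL/n\le2n^{-1/4}$ with $j\ge100$. Call a direction $\theta$ {\em $j$-bad} if
$$X([\theta-3\delta_j,\theta+3\delta_j])>7\alpha n\delta_j.$$
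The expected proportion of $j$-bad directions is at most $2^{-j}$. By Markov's inequality, we can fix a regular $\Gamma$ for which it is at most $j^22^{-j}$, for all $j$ and both summands. We choose the $\varrho_Q$ independently and uniformly among the rotations for which no side direction is $100$-bad. These are more than half of all rotations, and the last assertion follows.

If $|I_\gamma|\le\delta_j$ and $X(I_\gamma)>7\alpha n\delta_j$, then all directions within $2\delta_j$ of $I_\gamma$ are $j$-bad. This forces
\begin{equation}\label{7.1}
n\delta_j^2\ll j^2L.
\end{equation}
For the largest $j$, (\ref{7.1}) is false. Hence either $X(I_\gamma)\ll\alpha(L+n|I_\gamma|)$, or there is an index $j$ as above with $X(I_\gamma)\le14\alpha n\delta_j$. The arcs of the first kind contribute $O(\alpha n)$. By (\ref{7.1}), so do the $O(n^{1/4})$ exceptional arcs of the second kind.

Fix $j$ and a class of Lemma \ref{L8} for $\delta=\delta_j$, with a representative $K_0$. Suppose that a tile has an arc of index $j$ for some member of the class. Then the tile is within $O(j^2L)$ of the $i$-th part of $\partial K_0$, for some $i$ such that the rotated direction of $\fl_i$ is $j$-bad. There are $O(j^22^j/\delta_j)$ pairs of a tile and a nearby part, and each is bad with probability at most $2j^22^{-j}$. Different tiles are independent. By (\ref{1.4}) and a union bound, with probability at least $1-e^{-1/\delta_j}$ there are only $O((j^4+\log L)/\delta_j)$ such tiles, for all classes simultaneously.

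So we can fix the rotations such that each index $j$ contributes $O(\alpha n(j^4+\log L))$. For $X_{\rm low}$ we have $j\ll\log n$, and the total is $O(n)$. The other summand is bounded by $L^4$, so that only $j\ll\log L$ occur, and the total is at most $\Lambda n$.
\end{proof}

We fix $\Gamma$ and the rotations. For a convex body $K\subset[0,n]^2$, let $\mathcal A(K)$ be the following family of arcs. For each tile meeting $\partial K$, it contains the four sides of the unshifted square, and the arcs bounding the intersections of $K$ with the four rectangles. Here $\partial K$ is cut at the boundaries of the rectangles and where its direction passes a multiple of $n^{-1/4}$. Thus $\mathcal A(K)$ consists of a proper family and of $O(n/L)$ axis-parallel segments.

\begin{lemma}\label{L10}
For any given shifts, with probability at least $9/10$ over the perturbations, all convex bodies $K\subset[0,n]^2$ satisfy
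$$\sum_{\gamma\in\mathcal A(K)}\ \sum_{t\le L}T_R(\gamma)\le\Lambda n.$$
\end{lemma}

\begin{proof}
Fix $R$ with $t\le L$, and a class of Lemma \ref{L8} for $\delta=1/R$, with a representative $K_0$. Note that $n\delta^2\le L/R$. Let $K$ belong to the class. First consider the terms $(\gamma,q)$ in which $q$ is within a large absolute distance of an endpoint of $\gamma$, or of a division point of Lemma \ref{L8} on $\gamma$. There are $O(n/L+R)$ of them, and they contribute $O(\Xi t(n/L+R))=O(\Xi n)$.

By Lemma \ref{L4}(c), each other term is
$$\ll R^{-1}+\sum_{q'\sim q}\min(\Xi t,f_{q'}(\fl)),$$
where $\fl$ is one of the lines $\fl_i$ or carries a side of a rectangle. Let $Y$ be the sum of $\min(\Xi t,f_{q'}(\fl))$ over all triples of a rectangle, a line and a square $q'$ that arise in this way from some member of the class.

For each such triple, the line is followed near $q'$, within the tolerances of Lemma \ref{L4}(c), either by $\partial K_0$ or by a prolonged side of a rectangle in a tile close to $\partial K_0$. Hence each perturbation enters only $O(1)$ summands of $Y$. So $Y$ is a sum of independent variables bounded by $C\Xi t$.

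By (\ref{4.6}), the expected contribution of a rectangle is $O(\sum\overline S_R(\gamma_0))$. Here $\gamma_0$ runs through its prolonged sides and through the arcs of $\partial K_0$ in the rectangle enlarged by a constant. The contribution is also $O(\Xi tL)$, which is less than $L^4$. Lemma \ref{L9} therefore gives $\bE Y\le\Lambda n$. By (\ref{1.4}) and a union bound, with probability at least $1-e^{-R}$,
$$ Y\le2\,\bE Y+C\,\Xi t\,R\log(4t)\le\Lambda n$$
for all classes. It remains to sum over the $O(\log L)$ values of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
In each tile, before the shift, write the counting measure minus $n$ times Lebesgue measure as
$$(\wt\mu-\wt\mu*\phi_{R_0})+\beta_Q.$$
Here $\beta_Q$ consists of $\overline\mu-n$, of $\wt\mu*\phi_{R_0}$, and of the added or deleted points. The whole measure has mass zero. Hence $|\beta_Q(Q)|$ is bounded by Lemma \ref{L7}, applied to the square with its four sides. In particular, it is at most $L^3$. With the first assertion of Lemma \ref{L7}, it follows that $\beta_Q$ has total variation at most $n^{0.11}$.

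Let $\beta_Q^\circ$ be the shifted measure $\beta_Q$, minus the multiple of Lebesgue measure on $Q$ that has the same mass. Tiles that do not meet $\partial K$ contribute nothing to the discrepancy of $K$. By Lemmas \ref{L7}, \ref{L9} and \ref{L10}, with probability at least $9/10$, the discrepancy of every convex body $K\subset[0,n]^2$ is at most
$$ \Lambda n+\Big|\sum_Q\beta_Q^\circ(K)\Big|.$$

To bound the last sum, we condition on the perturbations and treat the positive and negative parts of the $\beta_Q$ separately. By Bronshtein's theorem \cite{Bro76}, the convex bodies in $[0,n]^2$ have an $\eta$-net in the Hausdorff metric with at most $\exp(C\sqrt{n/\eta})$ elements. We take $\eta=n^{-0.12}$. Each $K$ lies between an inner and an outer parallel set of an element of the net, and the areas of these two sets differ by $O(n^{0.88})$. For a fixed such set, the sum has $O(n)$ terms that do not vanish identically. They are independent, have mean zero because of the shifts, and are bounded by $n^{0.11}$. By Hoeffding's inequality, with probability at least $9/10$, all these sums are $O(n^{0.11}\sqrt{n\cdot n^{0.56}})=O(n^{0.89})$. By monotonicity of positive measures, passing to $K$ costs $O(n^{0.11}n^{0.88})$. So the sum is at most $n$ for all $K$.

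Thus, with positive probability, all convex bodies have discrepancy at most $\Lambda n$. By approximation, the same holds for all convex sets. Coinciding points can be separated at an arbitrarily small cost, as one sees by comparison with parallel sets. After rescaling, we have $D(n^3)\le\Lambda n$.

Finally, $D$ is subadditive and $N-n^3\ll Ln^2$. By (\ref{1.1}), the remaining points can be added at the cost $O(N^{1/3})$. Hence $D(N)\le\Lambda N^{1/3}$. If $M$ is large in terms of $\varepsilon$, and $N$ is large in terms of $M$, then $\Lambda\le(\log N)^\varepsilon$.
\end{proof}

\end{document}
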